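\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}

\def\bbN{\mathbb N}\def\bbZ{\mathbb Z}\def\bbQ{\mathbb Q}\def\bbF{\mathbb F}
\def\bff{\mathbf f}\def\bfB{\mathbf B}
\def\bfa{\mathbf a}\def\bfb{\mathbf b}\def\bfc{\mathbf c}\def\bfd{\mathbf d}
\def\cZ{\mathcal Z}\def\cL{\mathcal L}\def\cG{\mathcal G}\def\cS{\mathcal S}\def\cH{\mathcal H}
\def\fkm{\mathfrak m}\def\vt{\vartheta}\def\La{\Lambda}\def\ez{\epsilon}
\def\unu{\underline{\nu}}\def\udim{\underline{\dim}\,}
\def\leq{\leqslant}\def\geq{\geqslant}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Sym}{Sym}
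\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Wild quivers and Kac-Moody bases]
{Wild quivers and Kac-Moody bases: a PBW approach to the canonical bases in all symmetrizable types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Xiao, Xu and Zhao obtained the canonical basis of a tame quiver from a monomial basis and a PBW basis. We prove such a theorem for every symmetrizable Cartan datum and every convex preorder on the positive roots. We construct integral monomial and PBW bases, and show that the resulting bar-invariant basis is Lusztig's canonical basis, element by element and with no ambiguity of sign. We also describe the root vectors on each ray. They are divided powers on a real ray, products of Schur functions on an isotropic ray, and words in a free alphabet on any other imaginary ray. For nonsymmetric data the last two descriptions are proved up to sign.
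\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Let $(I,(-,-))$ be a symmetrizable Cartan datum with set of positive roots $R_+$. Let $\bff$ be the positive part of its quantized enveloping algebra, $\bff_\cZ$ the integral form over $\cZ=\bbZ[v,v^{-1}]$, and $\bfB$ the canonical basis. By Ringel (\cite{Ri}) and Green (\cite{Gr}), $\bff$ is the generic composition algebra of a valued quiver.

In finite type, Lusztig (\cite{L90}) obtained $\bfB$ in three steps. One forms a PBW basis, compares it with a basis of monomials, and corrects it to a bar-invariant basis by linear algebra.

In affine type, PBW bases leading to $\bfB$ were found by Beck-Chari-Pressley (\cite{BCP}) and Beck-Nakajima (\cite{BN}). See Muthiah-Tingley (\cite{MT}) for arbitrary convex orders, and Shoji-Zhou (\cite{SZ}) for associated monomial bases. Xiao-Xu-Zhao (\cite{XXZ}) carried out the three steps in the Ringel-Hall algebra of a tame quiver. Their main theorem matches each bar-invariant element with a specified element of $\bfB$. Xiao-Xu (\cite{XX}) extended it to tame valued quivers, in general up to sign. In symmetric affine type, positivity of the coefficients of $\bfB$ in PBW bases is due to McNamara (\cite{Mc}) and, for the basis of \cite{XXZ}, to Wu-Xiao (\cite{WX}).

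These constructions use the loop realization or the classification of modules, and neither is available in indefinite type. There, Lyndon words give PBW bases over $\bbQ(v)$ (\cite{Kh}), but we know of no relation between those bases and $\bfB$.

In this paper we remove the hypothesis on the type. Fix a convex preorder on $R_+$. From the product and the coproduct $r$ we define a projection $\La$ of $\bff_\cZ$. It replaces the operation of deleting modules from an element of the Ringel-Hall algebra. Applying $\La$ to monomials $\fkm^\bfa$ and orthogonalizing modulo $v^{-1}$, we obtain root vectors $E_\bfa$. The index set $\cG$ consists of sequences $\bfc=(\bfa_1,\dots,\bfa_k)$ arranged according to the preorder, and we put
$$\fkm^{\omega(\bfc)}=\fkm^{\bfa_1}\cdots\fkm^{\bfa_k},\qquad E(\bfc)=E_{\bfa_1}\cdots E_{\bfa_k}.$$
These definitions do not involve $\bfB$.

Each $\bfa_t$ turns out to be the string parameter of an element $b_t\in\bfB$. Exactly one element of $\bfB$ occurs in $b_1\cdots b_k$ and has $b_1\otimes\cdots\otimes b_k$ in its iterated coproduct. We denote it by $B(\bfc)$. Our main result is as follows.

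\begin{thm}\label{T1}
The following hold for every symmetrizable Cartan datum and every convex preorder.
\begin{enumerate}
\item[(a)] The sets $\{\fkm^{\omega(\bfc)}\mid\bfc\in\cG\}$ and $\{E(\bfc)\mid\bfc\in\cG\}$ are $\cZ$-bases of $\bff_\cZ$, related by a unitriangular matrix. The second is almost orthonormal.
\item[(b)] There is a unique bar-invariant $C(\bfc)\in E(\bfc)+\sum_{\bfc'\prec\bfc}v^{-1}\bbZ[v^{-1}]E(\bfc')$. We have
$$C(\bfc)=B(\bfc),$$
and $\bfc\mapsto B(\bfc)$ is a bijection from $\cG$ to $\bfB$.
\item[(c)] The coefficient of $E(\bfc)$ in $b\in\bfB$ is the coefficient of $b_1\otimes\cdots\otimes b_k$ in the iterated coproduct of $b$. For a symmetric datum it lies in $\bbN[v^{-1}]$.
\end{enumerate}
\end{thm}

The second theorem describes the factors of $E(\bfc)$.

\begin{thm}\label{T2}
Fix a convex order. Let $\beta\in\bbN I$ be the indivisible vector on a ray containing a root, and let $S$ consist of $1$ and the root vectors with weight on this ray.
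\begin{enumerate}
\item[(a)] If $(\beta,\beta)>0$, then $S$ consists of the divided powers of one element.
\item[(b)] If $(\beta,\beta)=0$, there are a subset $J\subset S$ and commuting elements $H_{u,k}\in S$ of weight $k|u|$, for $u\in J$ and $k\geq0$, such that the products
$$\prod_{u\in J}\det\big(H_{u,\lambda(u)_s-s+t}\big)_{s,t}$$
list $S$ up to signs, without repetition. Here $(\lambda(u))_{u\in J}$ runs over the families of partitions, almost all empty, and $H_{u,k}=0$ for $k<0$.
\item[(c)] If $(\beta,\beta)<0$, there is a subset $J\subset S$ such that the words in $J$ list $S$ up to signs, without repetition.
\end{enumerate}
For a symmetric datum all these signs are $+$. The number $m_n$ of elements of $J$ of weight $n\beta$ is given by $\sum_{d\mid n}m_d=\mult(n\beta)$ in case {\rm(b)}, and by $1-\sum_nm_nt^n=\prod_n(1-t^n)^{\mult(n\beta)}$ in case {\rm(c)}.
\end{thm}

The closest earlier work in general type is that of Tingley-Webster (\cite{TW}). They parametrize simple modules over KLR algebras by sequences of semicuspidal modules; compare \cite{BKT}. For symmetric data the simple modules give the dual of $\bfB$. In that case the labelling of $\bfB$, the triangularity and the positivity in Theorem \ref{T1} are therefore dual forms of their results. The factorization in Section \ref{S3} is a quantum version of Baumann's stability theory for graded bialgebras (\cite{Ba}), and formula \eqref{vertex} below is in the spirit of his polite bases. As far as we know, the following points are new beyond affine type.

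\begin{enumerate}
\item The root vectors lie in $\bff_\cZ$ and are computed from monomials. Their ordered products form a $\cZ$-basis of the whole of $\bff_\cZ$.
\item Theorem \ref{T1} holds for nonsymmetric data, where $\bfB$ lacks positivity and does not come from KLR algebras. The main difficulty is a sign. We remove it by using the connectivity of the graph of a polytope, an embedding of rank two data into larger ones, and folding modulo a prime.
\item Theorem \ref{T2} shows that the decoration on an imaginary edge of the polytope of $b\in\bfB$ is a family of partitions or a word. This is a partial answer to the question of describing these decorations outside affine type (\cite{TW}, \cite{Kam}).
\end{enumerate}

Our proofs use the existence of $\bfB$. We compute and count the letters in Theorem \ref{T2}(c), but give no closed formula for them. We do not determine the signs in Theorem \ref{T2}(b),(c) for nonsymmetric data; Theorem \ref{T1} does not depend on them.

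Section 2 collects the known facts that we use. We define $\La$ in Section 3 and construct the three bases in Section 4. Theorem \ref{T2} is proved in Section 5 and Theorem \ref{T1} in Section 6. Section 7 interprets $\La$ in Ringel-Hall algebras and compares our basis with that of \cite{XXZ}.

\section{Quantum groups and the canonical basis}

\subsection{Notations}
For $\nu=\sum\nu_ii\in\bbN I$ put $\hgt\nu=\sum\nu_i$, and write $\nu'\leq\nu$ if $\nu-\nu'\in\bbN I$. For $A\subset R_+$, let $\bbN A$ be the monoid generated by $A$. For a real root $\beta$ put $v_\beta=v^{(\beta,\beta)/2}$. If $x$ has weight $\beta$, its divided powers are $x^{(n)}=x^n/[n]^!_{v_\beta}$. The datum is called symmetric if $(i,i)=2$ for all $i$. Rational functions are expanded in $\bbQ((v^{-1}))$, and their degree is the largest exponent of $v$.

\subsection{The bilinear form and the coproduct}
We follow \cite[Chapter 1]{L}. Consider the free $\bbQ(v)$-algebra on $\theta_i$, $i\in I$, graded by $|\theta_i|=i$. Its tensor square has the product
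$$(x_1\otimes x_2)(y_1\otimes y_2)=v^{(|x_2|,|y_1|)}x_1y_1\otimes x_2y_2,$$
and $r$ is the homomorphism with $r(\theta_i)=\theta_i\otimes1+1\otimes\theta_i$. There is a unique symmetric bilinear form with
$$(1,1)=1,\qquad(\theta_i,\theta_j)=\delta_{ij}(1-v_i^{-2})^{-1},\qquad(x,yy')=(r(x),y\otimes y').$$
The algebra $\bff=\bigoplus\bff_\nu$ is the quotient by the radical, and $\bff_\cZ$ is generated by the $\theta_i^{(n)}$. The map $r$ is coassociative on $\bff$, and
\begin{equation}\label{rdiv}
r(\theta_i^{(n)})=\sum_{s+t=n}v_i^{st}\,\theta_i^{(s)}\otimes\theta_i^{(t)}.
\end{equation}
For $\unu=(\nu_1,\dots,\nu_k)$, let $r_{\unu}$ be the component of the iterated coproduct in $\bff_{\nu_1}\otimes\cdots\otimes\bff_{\nu_k}$.

The bar involution fixes each $\theta_i$ and inverts $v$. If $\bar x=x$ and $r(x)=\sum x_1\otimes x_2$, then by \cite[1.2.11]{L}
\begin{equation}\label{flip}
\sum\bar x_1\otimes\bar x_2=\sum v^{-(|x_1|,|x_2|)}x_2\otimes x_1.
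\end{equation}
By \cite[33.1.3]{L},
\begin{equation}\label{char}
\ch\bff=\sum_\nu\dim\bff_\nu\,e^\nu=\prod_{\alpha\in R_+}(1-e^\alpha)^{-\mult\alpha}.
\end{equation}

\subsection{The canonical basis}\label{canon}
A family $(x_s)$ is almost orthonormal if $(x_s,x_t)\in\delta_{st}+v^{-1}\bbZ[[v^{-1}]]$. We use the following results (\cite[14.2.3, 14.3.2, 14.4.2, 14.4.3, 14.4.13]{L}).
\begin{enumerate}
\item[(B1)] $\bfB=\bigsqcup\bfB_\nu$ is an almost orthonormal $\cZ$-basis of $\bff_\cZ$. It contains $1$, and its elements are bar-invariant.
\item[(B2)] Each $\theta_i^n\bff$ is spanned by a subset of $\bfB$. Put $t_i(b)=\max\{n\mid b\in\theta_i^n\bff\}$. There is a bijection $\pi_{i,n}$ from $\{b\mid t_i(b)=0\}$ to $\{b\mid t_i(b)=n\}$ with $\theta_i^{(n)}b\in\pi_{i,n}(b)+\theta_i^{n+1}\bff$.
\item[(B3)] The anti-automorphism $\sigma$ fixing all $\theta_i$ preserves $\bfB$.
\item[(B4)] For a symmetric datum, the structure constants of the product and of $r$ in $\bfB$ lie in $\bbN[v,v^{-1}]$.
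\end{enumerate}

Let $x=\sum c_sx_s\neq0$, where $(x_s)$ is almost orthonormal. Let $d=\max\deg c_s$, and let $a_s$ be the coefficient of $v^d$ in $c_s$. Then
\begin{equation}\label{deg}
(x,x_s)=a_sv^d+\text{lower terms},\qquad(x,x)=\Big(\sum a_s^2\Big)v^{2d}+\text{lower terms}.
\end{equation}
Hence the form on $\bff$ is anisotropic, and orthogonal projections onto graded subspaces exist. Moreover, a bar-invariant $x\in\bff_\cZ$ with $(x,x)\in1+v^{-1}\bbZ[[v^{-1}]]$ lies in $\pm\bfB$.

Together with (B2), this characterizes $\bfB$. So $\bfB$ is stable under diagram automorphisms and contains the canonical basis of every subdatum. Multiplying the form on $\bbZ I$ by a positive integer $d$ only replaces $v$ by $v^d$.

Let $\cL$ be the $\bbZ[v^{-1}]$-span of $\bfB$, and write $x\equiv y$ if $x-y\in v^{-1}\cL$. Let $b^*(x)$ be the coefficient of $b$ in $x$, and put
$$b_1^*\cdots b_k^*=(b_1^*\otimes\cdots\otimes b_k^*)\circ r_{(|b_1|,\dots,|b_k|)}.$$

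\subsection{Monomials}
Let $(i_1,i_2,\dots)$ be the periodic repetition of an enumeration of $I$. For a finitely supported sequence $\bfa=(a_1,a_2,\dots)$ in $\bbN$, put
$$\fkm^\bfa=\theta_{i_1}^{(a_1)}\theta_{i_2}^{(a_2)}\cdots,\qquad|\bfa|=\sum a_si_s.$$
We order these sequences lexicographically. The following lemma on string parameters is standard (see \cite{Kas}).

\begin{lemma}\label{string}
\begin{enumerate}
\item[(a)] There is an injection $b\mapsto\bfa(b)$ such that $b^*(\fkm^{\bfa(b)})=1$ and $b^*(\fkm^\bfa)=0$ for $\bfa>\bfa(b)$.
\item[(b)] For $b_1,\dots,b_k\in\bfB$, there are $b\in\bfB$ and $N\in\bbZ$ with $\bfa(b)=\sum\bfa(b_t)$ and
$$b_1^*\cdots b_k^*\in v^Nb^*+\sum_{\bfa(b')<\bfa(b)}\cZ\,b'^*.$$
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $a_1=t_{i_1}(b)$, write $b=\pi_{i_1,a_1}(b')$, and continue with $b'$ and $i_2$. The process reaches $1$, and the resulting sequence determines $b$. By (B2), $b^*(\theta_{i_1}^{(n)}x)$ is $0$ for $n>a_1$ and is $b'^*(x)$ for $n=a_1$. Iterating this proves (a).

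(b) The lexicographic order is compatible with addition. By \eqref{rdiv} and (a), the value of $b_1^*\cdots b_k^*$ on $\fkm^\bfa$ is $0$ for $\bfa>\sum\bfa(b_t)$, and is a power of $v$ for $\bfa=\sum\bfa(b_t)$. Now expand this form in the $b'^*$ and apply (a) to the term with the largest string.
\end{proof}

\section{Convex preorders and a factorization of $\bff$}\label{S3}

\subsection{Half-spaces}
If $x$ is homogeneous and $r_{(\nu',\nu'')}(x)\neq0$, we call $\nu'$ a left weight and $\nu''$ a right weight of $x$. A left weight of $xy$ is the sum of a left weight of $x$ and one of $y$, and likewise on the right. The map $\sigma$ exchanges left and right weights (\cite[1.2.8]{L}).

A real linear form $\vt$ on $\bbZ I$ is called generic if it does not vanish on $\bbN I\setminus\{0\}$. Generic forms are dense. For generic $\vt$, let $\bff^+_\vt$ be spanned by the homogeneous elements whose nonzero right weights have $\vt>0$. Let $\bff^-_\vt$ be spanned by those whose nonzero left weights have $\vt<0$. These are subalgebras, and
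\begin{equation}\label{perp}
(\bff^+_\vt)^\perp=\sum_{\vt(\eta)<0}\bff\,\bff_\eta,\qquad(\bff^-_\vt)^\perp=\sum_{\vt(\eta)>0}\bff_\eta\,\bff.
\end{equation}

Take generic forms $\vt_1,\dots,\vt_{l-1}$, and put $\vt_0=-\hgt$ and $\vt_l=\hgt$. Let $\La_t$ be the orthogonal projection onto $\bff^t=\bff^+_{\vt_t}\cap\bff^-_{\vt_{t-1}}$. Fix $\nu$. For $\unu\in(\bbN I)^l$ with sum $\nu$, define
$$h(\unu)=\sum_{t=1}^{l-1}\vt_t(\nu_1+\cdots+\nu_t),\qquad F_{>c}=\sum_{h(\unu)>c}\bff_{\nu_1}\cdots\bff_{\nu_l}\subset\bff_\nu.$$
The spaces $F_{>c}$ are bar-stable.

\begin{lemma}\label{straight}
For $x_t\in\bff_{\nu_t}$ we have $x_1\cdots x_l-\La_1(x_1)\cdots\La_l(x_l)\in F_{>h(\unu)}$. Consequently $F_{>c}=\sum_{h(\unu)>c}\bff^1_{\nu_1}\cdots\bff^l_{\nu_l}$.
\end{lemma}
\begin{proof}
By \eqref{perp}, $x_t-\La_t(x_t)$ is a sum of products $yz$ with $\vt_t(|z|)<0$ or $\vt_{t-1}(|y|)>0$. In the first case, regard $z$ as part of the next factor. In the second, regard $y$ as part of the previous factor. Either move increases $h$, which proves the first claim. The second follows by descending induction on the finitely many values of $h$.
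\end{proof}

\begin{lemma}\label{half}
Let $\vt$ be generic and $A^\pm=\{\alpha\in R_+\mid\pm\vt(\alpha)>0\}$.
\begin{enumerate}
\item[(a)] Multiplication $\bff^+_\vt\otimes\bff^-_\vt\to\bff$ is a bijective isometry.
\item[(b)] $\ch\bff^\pm_\vt=\prod_{\alpha\in A^\pm}(1-e^\alpha)^{-\mult\alpha}$.
\item[(c)] A homogeneous element lies in $\bff^+_\vt$ if and only if its right weights lie in $\bbN A^+$. It lies in $\bff^-_\vt$ if and only if its left weights lie in $\bbN A^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $x,x'\in\bff^+_\vt$ and $y,y'\in\bff^-_\vt$ we have
$$(xy,x'y')=\sum v^{(|x_2|,|y_1|)}(x_1y_1,x')(x_2y_2,y').$$
In a nonzero term, $|y_1|$ is a left weight of $y$ and a right weight of $x'$, so it is $0$. Similarly $|x_2|=0$. Thus $(xy,x'y')=(x,x')(y,y')$. Surjectivity is Lemma \ref{straight} for $l=2$.

(b) By induction on the weight, a series with constant term $1$ has only one factorization into two such series whose other terms have $\vt>0$ and $\vt<0$ respectively. Compare (a) with \eqref{char}.

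(c) Coassociativity gives $r(\bff^+_\vt)\subset\bff\otimes\bff^+_\vt$. By (b), the right weights of elements of $\bff^+_\vt$ therefore lie in $\bbN A^+$. The converse is clear, and $\bff^-_\vt$ is treated in the same way.
\end{proof}

\subsection{Convex preorders}
\begin{definition}[cf. \cite{TW}]
A convex preorder is a decomposition of $R_+$ into a totally ordered family of disjoint classes $\rho$, possibly empty, with the following property. For each $\rho$ and each finite $A\subset R_+$, some linear form is positive on $A\cap R_{\leq\rho}$ and negative on $A\cap R_{>\rho}$. Here $R_{\leq\rho}$ is the union of the classes $\leq\rho$, and so on. It is a convex order if each class lies on a ray.
\end{definition}

Any real linear form $\xi$ gives a convex preorder $\{\xi>0\}<\{\xi=0\}<\{\xi<0\}$, which we call the preorder of $\xi$. We omit the middle class when $\xi$ is generic. If the $\xi(i)$ are linearly independent over $\bbQ$, then arranging the roots by decreasing $\xi/\hgt$ gives a convex order.

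Fix a convex preorder. Note that $\bbN\rho\cap\bbN\rho'=\{0\}$ for $\rho\neq\rho'$. Let $\bff^\rho$ be the subalgebra spanned by the homogeneous elements with right weights in $\bbN R_{\leq\rho}$ and left weights in $\bbN R_{\geq\rho}$.

A type of weight $\nu$ is a sequence $\unu=(\nu_1,\dots,\nu_k)$ with sum $\nu$ such that $0\neq\nu_t\in\bbN\rho(t)$ for classes $\rho(1)<\cdots<\rho(k)$. These classes are determined by $\unu$. We put $\bff(\unu)=\bff^{\rho(1)}_{\nu_1}\cdots\bff^{\rho(k)}_{\nu_k}$.

\subsection{The projection $\La$}\label{proj}
Let $\mu$ denote multiplication. Define $\La(1)=1$ and, by induction on $\nu$,
\begin{equation}\label{defLa}
\La(x)=x-\sum_{\unu,\ k\geq2}\mu\,\La^{\otimes k}\,r_{\unu}(x)\qquad(x\in\bff_\nu),
\end{equation}
where the sum runs over the types of weight $\nu$ and length $k\geq2$. This formula is modelled on the Harder-Narasimhan recursion (\cite{Re}). By \eqref{rdiv}, $\La(\bff_\cZ)\subset\bff_\cZ$.

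When working in weights $\leq\nu$, we choose classes $\rho_1<\cdots<\rho_l$ that together contain all roots $\leq\nu$. We also choose generic forms $\vt_t$, positive on the roots $\leq\nu$ in $R_{\leq\rho_t}$ and negative on the other roots $\leq\nu$. By Lemma \ref{half}(c), $\bff^t=\bff^{\rho_t}$ in weights $\leq\nu$. Inserting zeros turns a type into an $l$-tuple, so $h$ is defined on types.

\begin{proposition}\label{fact}
\begin{enumerate}
\item[(a)] $\ch\bff^\rho=\prod_{\alpha\in\rho}(1-e^\alpha)^{-\mult\alpha}$.
\item[(b)] $\bff_\nu$ is the orthogonal sum of the $\bff(\unu)$, and $\mu:\bigotimes_t\bff^{\rho(t)}_{\nu_t}\to\bff(\unu)$ is a bijective isometry.
\item[(c)] If $\nu\in\bbN\rho$, then $\La$ is the orthogonal projection of $\bff_\nu$ onto $\bff^\rho_\nu$. If $\nu$ lies in no $\bbN\rho$, then $\La(\bff_\nu)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We work in weights $\leq\nu$. By Lemma \ref{half}(c),
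$$\bff^1\cdots\bff^t\subset\bff^+_{\vt_t},\qquad\bff^{t+1}\cdots\bff^l\subset\bff^-_{\vt_t}.$$
Repeated use of Lemma \ref{half}(a) shows that $\bff^1\otimes\cdots\otimes\bff^l\to\bff$ is an isometry. It is onto by Lemma \ref{straight}. So both inclusions are equalities, and (a) follows from Lemma \ref{half}(b). In particular the weights of $\bff^\rho$ lie in $\bbN\rho$, which gives (b).

For (c), use induction on $\nu$. The term of \eqref{defLa} indexed by $\unu$ lies in $\bff(\unu)$. By (b), its inner product with $y_1\cdots y_k\in\bff(\unu)$ is $(r_{\unu}(x),y_1\otimes\cdots\otimes y_k)=(x,y_1\cdots y_k)$. Hence this term is the orthogonal projection of $x$ onto $\bff(\unu)$, and (c) follows from (b).
\end{proof}

For a type $\unu$ and $x_t\in\bff_{\nu_t}$, Lemma \ref{straight} now reads
\begin{equation}\label{tri}
x_1\cdots x_k-\La(x_1)\cdots\La(x_k)\in F_{>h(\unu)}=\bigoplus_{h(\unu')>h(\unu)}\bff(\unu').
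\end{equation}
Taking $k=1$, we see that if $(\nu)$ is a type, then every other type with $\bff(\unu)\neq0$ has a larger value of $h$.

\section{Monomial, PBW and bar-invariant bases}

\subsection{Semistable elements}
We call $b\in\bfB\setminus\{1\}$ semistable if $\La(b)\neq0$. Let $\cS_\nu$ be the set of sequences $\bfb=(b_1,\dots,b_k)$ of semistable elements whose weights form a type of weight $\nu$. Write $h(\bfb)$ for the value of $h$ on that type, and put $E(\bfb)=\La(b_1)\cdots\La(b_k)$. Formula \eqref{defLa} says that
\begin{equation}\label{expand}
x=\sum_{\bfb\in\cS_\nu}(b_1^*\cdots b_k^*)(x)\,E(\bfb)\qquad(x\in\bff_\nu).
\end{equation}

\begin{proposition}\label{upto}
\begin{enumerate}
\item[(a)] If $b$ is semistable, then $\La(b)\equiv b$.
\item[(b)] The $E(\bfb)$ form an almost orthonormal $\cZ$-basis of $\bff_\cZ$ and a $\bbZ[v^{-1}]$-basis of $\cL$.
\item[(c)] There are a bijection $B:\cS_\nu\to\bfB_\nu$ and signs $\ez(\bfb)$, equal to $1$ in length one, such that
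\begin{equation}\label{BE}
\ez(\bfb)B(\bfb)\in E(\bfb)+\sum_{h(\bfb')>h(\bfb)}v^{-1}\bbZ[v^{-1}]\,E(\bfb').
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $\nu$. Let $K$ be the kernel of $\La$ on $\bff_\nu$, that is, the sum of the $\bff(\unu)$ of length $\geq2$. By (a) in smaller weights and Proposition \ref{fact}(b), the $E(\bfb)$ of length $\geq2$ are almost orthonormal. By \eqref{expand}, they form a $\cZ$-basis of $K\cap\bff_\cZ$.

Since $b_1\cdots b_k$ is bar-invariant, \eqref{tri} gives $\overline{E(\bfb)}-E(\bfb)\in F_{>h(\bfb)}\cap\bff_\cZ\subset K$. So the bar involution is unitriangular in this basis. Lusztig's lemma (\cite[24.2.1]{L}) then provides a unique bar-invariant element in the right side of \eqref{BE}. By \eqref{deg}, it is $\ez(\bfb)B(\bfb)$ for some sign $\ez(\bfb)$ and some $B(\bfb)\in\bfB$. These $B(\bfb)$ form a basis of $K$. Hence the remaining elements of $\bfB_\nu$ are exactly the semistable ones.

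Let $b\in\bfB_\nu$ be semistable. Then $y=b-\La(b)$ is a $\cZ$-combination of the above $B(\bfb)$, and
$$(y,B(\bfb))=(b,B(\bfb))\in v^{-1}\bbZ[[v^{-1}]].$$
By \eqref{deg}, $y\in v^{-1}\cL$. This proves (a), and also \eqref{BE} for $\bfb=(b)$ with $B(\bfb)=b$. Finally, (b) follows from (c) and (B1).
\end{proof}

\begin{corollary}\label{label}
$B(\bfb)$ is the only $b\in\bfB$ with $b^*(b_1\cdots b_k)\neq0$ and $(b_1^*\cdots b_k^*)(b)\neq0$. Both numbers equal $\ez(\bfb)$.
\end{corollary}
\begin{proof}
By \eqref{BE}, $F_{>c}$ is spanned by the $B(\bfb')$ with $h(\bfb')>c$. By \eqref{tri}, $b_1\cdots b_k\in\ez(\bfb)B(\bfb)+F_{>h(\bfb)}$. By \eqref{expand}, $b_1^*\cdots b_k^*$ is the coefficient of $E(\bfb)$. So it vanishes on $F_{>h(\bfb)}$ and takes the value $\ez(\bfb)$ on $B(\bfb)$.
\end{proof}

\subsection{Root vectors}
We now obtain the elements $\La(b)$ without reference to $\bfB$. Call $\bfa\neq0$ good if $\La(\fkm^\bfa)$ is not in the span of the $\La(\fkm^{\bfa'})$ with $\bfa'>\bfa$ and $|\bfa'|=|\bfa|$. This is a finite test. Indeed, deleting a block of $|I|$ consecutive zeros from a sequence does not change the monomial and does not decrease the sequence.

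\begin{proposition}\label{root}
There is a unique family $(E_\bfa)$, indexed by the good sequences, with $E_\bfa\in\bff_{|\bfa|}$ and
$$\La(\fkm^\bfa)\in E_\bfa+\sum_{\bfa'>\bfa,\ |\bfa'|=|\bfa|}\bbZ[v+v^{-1}]\,E_{\bfa'},\qquad(E_\bfa,E_{\bfa'})\in v^{-1}\bbZ[[v^{-1}]]\quad(\bfa\neq\bfa').$$
The good sequences are the $\bfa(b)$ with $b$ semistable, and $E_{\bfa(b)}=\La(b)$.
\end{proposition}
\begin{proof}
By Lemma \ref{string}(a), the $\fkm^{\bfa'}$ with $\bfa'>\bfa$ span the same space as the $b'$ with $\bfa(b')>\bfa$. Modulo this space, $\fkm^\bfa$ is $b$ if $\bfa=\bfa(b)$, and is $0$ if $\bfa$ is not of this form. The nonzero $\La(b)$ are linearly independent, so the good sequences are as stated.

The coefficients of a monomial in $\bfB$ are bar-invariant. Hence the $\La(b)$ satisfy both conditions. For uniqueness, use descending induction on $\bfa$. Two candidates for $E_\bfa$ differ by a combination of the $E_{\bfa'}$ with bar-invariant coefficients. By \eqref{deg} these coefficients have negative degree, so they vanish.
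\end{proof}

We call the $E_\bfa$ the root vectors. To compute $E_\bfa$, start with $x=\La(\fkm^\bfa)$. Among the $(x,E_{\bfa'})$ with $\bfa'>\bfa$, choose one of largest degree, with leading term $cv^d$. Subtract $c(v^d+v^{-d})E_{\bfa'}$ from $x$ if $d>0$, and $cE_{\bfa'}$ if $d=0$. By \eqref{deg}, after finitely many such steps all degrees are negative, and then $x=E_\bfa$.

\subsection{The index set and the three bases}\label{three}
Let $\cG$ be the set of sequences $\bfc=(\bfa_1,\dots,\bfa_k)$ of good sequences whose weights form a type. Put
$$\fkm^{\omega(\bfc)}=\fkm^{\bfa_1}\cdots\fkm^{\bfa_k},\qquad E(\bfc)=E_{\bfa_1}\cdots E_{\bfa_k}.$$
For $\bfc'\neq\bfc$ of the same weight, write $\bfc'\prec\bfc$ if $h(\bfc')>h(\bfc)$, or if the two have the same type and $\bfa'_t\geq\bfa_t$ for all $t$.

Proposition \ref{root} identifies $\cG$ with $\bigsqcup\cS_\nu$, and the $E(\bfc)$ with the $E(\bfb)$. We write $B(\bfc)$ and $\ez(\bfc)$ accordingly. By \eqref{tri} and Proposition \ref{root},
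\begin{equation}\label{mE}
\fkm^{\omega(\bfc)}\in E(\bfc)+\sum_{\bfc'\prec\bfc}\cZ\,E(\bfc').
\end{equation}
Monomials are bar-invariant, so Lusztig's lemma gives a unique bar-invariant element
$$C(\bfc)\in E(\bfc)+\sum_{\bfc'\prec\bfc}v^{-1}\bbZ[v^{-1}]\,E(\bfc').$$
By uniqueness and \eqref{BE}, we have
\begin{equation}\label{CB}
C(\bfc)=\ez(\bfc)B(\bfc).
\end{equation}

\section{The root vectors on a ray}

In this section we prove Theorem \ref{T2}. Let $\rho$ be the class on the ray of $\beta$. Let $S_n$ be the set of elements of $S$ of weight $n\beta$, which we say have degree $n$. Let $r_0$ be the sum of the components $r_{(m\beta,n\beta)}$.

\subsection{The product and the coproduct}\label{ray}
Take for $\nu$ a large multiple of $\beta$, and let $\rho=\rho_t$ as in Section \ref{proj}. Some positive combination $\xi$ of $\vt_{t-1}$ and $\vt_t$ vanishes on $\beta$. Among the roots $\leq\nu$, it is positive on $R_{<\rho}$ and negative on $R_{>\rho}$. So we may take $\vt_{t-1}=\xi-\kappa\hgt$ and $\vt_t=\xi+\kappa\hgt$ with $\kappa>0$ small. Therefore a nonzero $x$ of weight $\leq\nu$ lies in $\bff^\rho$ if and only if $\xi(|x|)=0$ and $\xi\leq0$ on its left weights.

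For such $x$, coassociativity shows that each component $r_{(\nu',\nu'')}(x)$ with $\xi(\nu')=0$ lies in $\bff^\rho\otimes\bff^\rho$. In particular, $\xi<0$ on the left weights of $x$ outside $\bbN\beta$.

\begin{lemma}\label{mult}
The map $r_0:\bff^\rho\to\bff^\rho\otimes\bff^\rho$ is an algebra homomorphism. On $\bigoplus_n\bff_{n\beta}$ we have $\La(xy)=\La(x)\La(y)$ and $r_0\La=(\La\otimes\La)r_0$.
\end{lemma}
\begin{proof}
The first claim follows from the above description. By \eqref{perp}, the kernel of $\La$ on $\bff_{n\beta}$ is $\sum_{\xi(\eta)>0}\bff_\eta\bff_{n\beta-\eta}$. These kernels form a two-sided ideal of $\bigoplus\bff_{n\beta}$, complementary to the subalgebra $\bff^\rho$. So $\La$ is multiplicative. The last identity is the adjoint of this one.
\end{proof}

Thus the structure constants of the product and of $r_0$ in the basis $S$ are those of $\bfB$ at the corresponding semistable elements. In particular, those of the product are bar-invariant.

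\subsection{Real rays}
Let $(\beta,\beta)>0$. Then $\beta$ is a real root and $\rho=\{\beta\}$ (\cite[Chapter 5]{Kac}). By Proposition \ref{fact}(a), $S_n$ has one element $X_n=\La(b_n)$. Write
$$X_1^n=gX_n,\qquad r_{(\beta,\dots,\beta)}(X_n)=c\,X_1^{\otimes n}.$$
By Lemma \ref{mult}, $(b_1^*)^n=c\,b_n^*$. So $c$ is a power of $v$, by Lemma \ref{string}(b). Since $r_0(X_1)=X_1\otimes1+1\otimes X_1$, we have
$$gc=\sum_{w\in\mathfrak S_n}v_\beta^{2\ell(w)}=v_\beta^{n(n-1)/2}[n]^!_{v_\beta}.$$
As $g$ is bar-invariant, $g=[n]^!_{v_\beta}$. Hence $X_n=X_1^{(n)}$, which is Theorem \ref{T2}(a).

\subsection{Imaginary rays}
Let $(\beta,\beta)\leq0$.

\begin{lemma}\label{integer}
The group $\bbZ S$ is closed under multiplication. The structure constants of $r_0$ lie in $\bbZ[v^{-1}]$. Their constant terms define the map $\Delta:\bbZ S\to\bbZ S\otimes\bbZ S$ adjoint to multiplication, for the form $\langle-,-\rangle$ in which $S$ is orthonormal.
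\end{lemma}
\begin{proof}
Use induction on the degree $n$. Let $x\in S_m$ and $y\in S_{n-m}$ with $0<m<n$. The component of $r_0(x)r_0(y)$ of bidegree $(m,n-m)$ involves only products and coproducts of degree $<n$. Its twisting factors are nonpositive powers of $v$. Hence
$$(xy,xy)=(r_0(x)r_0(y),x\otimes y)\in\bbZ[[v^{-1}]].$$
By \eqref{deg}, the coefficients of $xy$ lie in $\bbZ[v^{-1}]$. They are bar-invariant, so they are integers. The other claims follow from $(r_0(z),x\otimes y)=(z,xy)$ and \eqref{deg}.
\end{proof}

An element $u$ of positive degree is primitive if $\Delta(u)=u\otimes1+1\otimes u$. Equivalently, it is orthogonal to all products of two elements of positive degree. Let $J$ be the set of primitive elements of $S$.

\subsection{Rays with $(\beta,\beta)<0$}
In $r_0(x)r_0(y)$, the terms with $|x_2|\neq0$ and $|y_1|\neq0$ vanish at $v^{-1}=0$. Thus
$$\Delta(xy)=(x\otimes1)\Delta(y)+\Delta(x)(1\otimes y)-x\otimes y,$$
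which is the unital infinitesimal relation of Loday-Ronco (\cite{LR}). For $u_1,\dots,u_k\in J$ it gives
$$\Delta(u_1\cdots u_k)=\sum_{t=0}^ku_1\cdots u_t\otimes u_{t+1}\cdots u_k.$$
Hence $\langle u_1\cdots u_k,uy\rangle=\delta_{u_1,u}\langle u_2\cdots u_k,y\rangle$ for $u\in J$. So the words in $J$ are orthonormal. Up to sign, they are therefore distinct elements of $S$.

Suppose that $z\in S$ is not $\pm$ a word, and has least degree with this property. Then $z$ is orthogonal to all words, and so to all products. Thus $z\in J$, a contradiction. This proves Theorem \ref{T2}(c).

\subsection{Isotropic rays}
Let $(\beta,\beta)=0$. Now $\Delta$ is a homomorphism for the untwisted product. For symmetric data one could quote Zelevinsky's classification of positive self-adjoint Hopf algebras (\cite{Z}). We adapt that theory, using strings in place of positivity.

The form $\langle-,-\rangle$ is positive definite, so $\bbQ S$ is generated by primitive elements. The commutator of two of them is primitive and is a sum of products, so it is zero. Hence $\bbZ S$ is commutative.

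Put $\bfa(\La(b))=\bfa(b)$. We claim that for $x,y\in S$ there is $z\in S$ with
\begin{equation}\label{lead}
\bfa(z)=\bfa(x)+\bfa(y),\qquad xy\in z+\sum_{\bfa(z')<\bfa(z)}\bbZ z'.
\end{equation}
By Lemmas \ref{string}(b) and \ref{mult}, the element $z$ with the largest string such that $x\otimes y$ occurs in $r_0(z)$ has string $\bfa(x)+\bfa(y)$, and the coefficient is some $v^N$. By \eqref{flip}, the coefficient of $y\otimes x$ is $v^{-N}$. Lemma \ref{integer} gives $N=0$, and then \eqref{lead}.

For $u\in J$, let $H_{u,k}\in S$ be the element with string $k\bfa(u)$. It is the leading term of $u^k$, and $\langle H_{u,k},u^k\rangle=1$.

Let $\Sym_J$ be the tensor product of copies of the ring of symmetric functions, indexed by $J$. Let $h_{u,k}$ be the $k$-th complete symmetric function in the factor $u$, placed in degree $k\deg u$. We call the tensor products of Schur functions Schur elements. They form an orthonormal basis, and the adjoint of the product is the ring homomorphism with $h_{u,k}\mapsto\sum_a h_{u,a}\otimes h_{u,k-a}$. Theorem \ref{T2}(b) follows from the Jacobi-Trudi formula and the next proposition.

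\begin{proposition}
The ring homomorphism $\psi:\Sym_J\to\bbZ S$ with $\psi(h_{u,k})=H_{u,k}$ is a bijective isometry.
\end{proposition}
\begin{proof}
Assume this in degrees $<n$. Then $\psi$ commutes with the coproducts in those degrees. Let $D$ be the span, in degree $n$, of the products of two elements of positive degree. Both coproducts are multiplicative, so $\psi$ commutes with them on $D$. By adjointness, $\psi$ is an isometry on $D$.

Consider the $u\in J$ for which $k_u=n/\deg u$ is an integer $\geq2$, and write $h_u=h_{u,k_u}$. Call $u$ settled if $\langle\psi(h_u),\psi(d)\rangle=\langle h_u,d\rangle$ for all $d\in D$. Let $V$ be spanned by $D$ and the $h_u$ with $u$ settled. Pairing with $u^{k_u}$ shows that the corresponding $\psi(h_u)\in S$ are distinct. So $\psi$ is an isometry on $V$.

Suppose that some $u$ is not settled. Choose one with $k_u\bfa(u)$ largest, and put $z=\psi(h_u)$. We compute $\langle z,\psi(fg)\rangle$ for Schur elements $f,g$ of positive degrees with sum $n$.

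First suppose that $fg$ does not lie in a single factor indexed by an unsettled element. Then $fg$ is a sum of Schur elements $s\in V$ orthogonal to $h_{u,1}^{k_u}$. Each $\psi(s)$ lies in $\pm S$ and is orthogonal to $u^{k_u}$, so it is not $\pm z$. Hence $\langle z,\psi(fg)\rangle=0$.

Next suppose that $f$ and $g$ lie in the factor of an unsettled $u'$, and are indexed by partitions of $a$ and $k_{u'}-a$. The element $\pm\psi(f)\in S$ occurs in $u'^a$. So its string is at most $a\,\bfa(u')$, with equality only for $f=h_{u',a}$. The same applies to $g$. By \eqref{lead} and the choice of $u$, the number $\langle z,\psi(fg)\rangle$ is $1$ if $f,g$ are complete symmetric functions and $k_{u'}\bfa(u')=k_u\bfa(u)$. Otherwise it is $0$.

Let $U$ be the set of unsettled $u'$ with $k_{u'}\bfa(u')=k_u\bfa(u)$. We have shown that
$$\langle z,\psi(d)\rangle=\sum_{u'\in U}\langle h_{u'},d\rangle\qquad(d\in D).$$
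The orthogonal projection of $h_k$ onto the span of products is $h_k-p_k/k$, where $p_k$ is the power sum. Its square norm is $1-1/k$. Hence
$$1=\langle z,z\rangle\geq\sum_{u'\in U}(1-1/k_{u'}).$$
The integers $k_{u'}\geq2$ are distinct, because $\bfa$ is injective. Since $\frac12+\frac23>1$, we get $U=\{u\}$. So $u$ is settled, a contradiction.

Thus $V$ is spanned by all Schur elements of degree $n$ other than the $h_{u,1}$ with $\deg u=n$. None of these is orthogonal to $D$. So $\psi$ maps them, up to sign, to distinct nonprimitive elements of $S_n$. The remaining elements of $S_n$ are orthogonal to $\psi(D)$, so they are exactly the elements of $J\cap S_n$. This completes the induction.
\end{proof}

\subsection{End of the proof of Theorem \ref{T2}}
For a symmetric datum, (B4) shows that products of elements of $S$ lie in $\bbN S$. So the words in (c) lie in $S$. In (b), each product of determinants has positive inner product with $\prod u^{|\lambda(u)|}\in\bbN S$, so it also lies in $S$. The formulas for $m_n$ follow from Proposition \ref{fact}(a). \qed

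\subsection{An example}
Let $I=\{i,j\}$, with $(i,i)=(j,j)=2$ and $(i,j)=-3$. Take the convex order beginning with $i$, and let $\beta=i+j$. The root vector of weight $\beta$ is
$$X=\La(\theta_j\theta_i)=\theta_j\theta_i-v^{-3}\theta_i\theta_j.$$
Since $\mult\beta=\mult2\beta=1$, we have $m_1=m_2=1$. The root vectors of weight $2\beta$ are the word $X^2=\La(\theta_j\theta_i\theta_j\theta_i)$ and the new letter $\La(\theta_j^{(2)}\theta_i^{(2)})$. For the Kronecker quiver, by contrast, the square of the root vector of weight $i+j$ is a sum of two root vectors.

\section{The bar-invariant basis is the canonical basis}

\subsection{Separated pairs}\label{sep}
A homogeneous element $x$ is called normalized if $x\equiv b$ for some $b\in\bfB$. A pair $(x,y)$ of homogeneous elements is separated by a linear form $\vt$ if $\vt$ is positive on the nonzero right weights of $x$ and negative on the nonzero left weights of $y$. We may always take $\vt$ generic, and then the condition says that $x\in\bff^+_\vt$ and $y\in\bff^-_\vt$. We shall prove that every Cartan datum has the following property.
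\begin{enumerate}
\item[(P)] The product of a separated pair of normalized elements is normalized.
\end{enumerate}
Cutting the product $E(\bfb)$ at any place gives a separated pair. So (P) in weights $\leq\nu$ implies that $\ez(\bfb)=1$ for all $\bfb\in\cS_\nu$, for every convex preorder.

For the preorder of a generic $\vt$ we write $E_\vt(b_1,b_2)$, $B_\vt(b_1,b_2)$ and $\ez_\vt(b_1,b_2)$, allowing $b_1$ or $b_2$ to be $1$. Here $h(b_1,b_2)=\vt(|b_1|)$.

Suppose that $\vt$ separates $(x,y)$, with $x\equiv b_1$ and $y\equiv b_2$. Then $x=\La(x)\in\La(b_1)+v^{-1}\La(\cL)$. Since $\La(\cL)\subset\cL$, we have $\La(b_1)\neq0$. The same holds for $y$, and so
\begin{equation}\label{pair}
xy\equiv E_\vt(b_1,b_2)\equiv\ez_\vt(b_1,b_2)\,B_\vt(b_1,b_2).
\end{equation}
Thus one of $\pm xy$ is normalized, and (P) says that all the signs $\ez_\vt$ are $1$.

Given $\nu$ and $i$, let $\vt^i$ be a generic form that is positive on $i$ and negative on all weights $\leq\nu$ outside $\bbN i$.

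\begin{lemma}\label{easy}
\begin{enumerate}
\item[(a)] All signs $\ez_{\vt^i}$ in weight $\nu$ are $1$. If $b\in\bfB_\nu$, then $b=B_{\vt^i}(\theta_i^{(n)},b')$ with $n=t_i(b)$.
\item[(b)] Property {\rm(P)} holds for symmetric data, and for rank two data with $(i,j)=0$.
\item[(c)] Property {\rm(P)} holds in type $B_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $b=\pi_{i,n}(b')$. By \eqref{perp}, $(\bff^-_{\vt^i})^\perp=\theta_i\bff$ in weights $\leq\nu$, so $\La(b')\neq0$. Also $F_{>\vt^i(ni)}=\theta_i^{n+1}\bff\cap\bff_\nu$. Modulo this space, $\theta_i^{(n)}b'$ equals $b$ by (B2). It also equals $\ez_{\vt^i}(\theta_i^{(n)},b')B_{\vt^i}(\theta_i^{(n)},b')$, by \eqref{tri} and \eqref{BE}. This proves (a).

(b) For symmetric data, use Corollary \ref{label} and (B4). If $(i,j)=0$, the only positive roots are $i$ and $j$, and (a) applies.

(c) Let $(x,y)$ be a counterexample of minimal weight $\nu$, separated by $\vt$. Name the simple roots so that $\vt(i)>0>\vt(j)$. Let $i<\alpha<\beta<j$ be the convex order beginning with $i$; it refines the preorder of $\vt$. Expand $x$ and $y$ in its PBW basis. By minimality, $xy\equiv E(\bfb)$ for some $\bfb$, and then $\ez(\bfb)=-1$.

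If $\bfb$ began with $\theta_i^{(n)}$, then $E(\bfb)$ would be normalized, by (a) and minimality. By (B3), $\bfb$ cannot end with $\theta_j^{(n)}$ either. So $\bfb=(b_1,b_2)$ has type $(m\alpha,n\beta)$.

Write $i=s\alpha-s'\beta$ and $j=-t\alpha+t'\beta$, with $s,s',t,t'>0$. If $\nu=wi+m'\alpha+n'\beta+zj$ with coefficients in $\bbN$, then $wi+m'\alpha=m\alpha+zt\alpha-ws'\beta$. So each of the three terms
$$\vt_1(wi),\qquad\vt_2(wi+m'\alpha),\qquad\vt_3(\nu-zj)$$
of $h$ is least when $w=z=0$. Thus $h(\bfb)$ is minimal. By \eqref{expand} and \eqref{BE}, we get $b_1^*b_2^*=\ez(\bfb)B(\bfb)^*$. Lemma \ref{string}(b) now gives $\ez(\bfb)=1$, a contradiction.
\end{proof}

\subsection{Reduction to rank two}
For $b\in\bfB_\nu$, let $\Pol(b)$ be the convex hull of the $\nu'$ with $b^*(\bff_{\nu'}\bff_{\nu-\nu'})\neq0$. This is the analogue for $\bfB$ of the polytopes in \cite{BKT}, \cite{TW} and \cite{Ba}. We use Balinski's theorem (\cite{Bal}): the graph of a convex polytope of dimension $d$ stays connected when fewer than $d$ vertices are removed.

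\begin{proposition}\label{rank2}
If {\rm(P)} holds for all subdata of rank two, then it holds for the datum itself.
\end{proposition}
\begin{proof}
We use induction on the weight $\nu$. We may assume that the support of $\nu$ has at least three elements. Fix $b\in\bfB_\nu$.

Let $\vt$ be generic, and write $b=B_\vt(b_1,b_2)$. Let $x\in\bff_{\nu'}$ and $y\in\bff_{\nu-\nu'}$ with $\vt(\nu')\geq\vt(|b_1|)$. Then $b^*$ vanishes on $F_{>\vt(\nu')}$, so Lemma \ref{straight} and \eqref{BE} give
\begin{equation}\label{vertex}
b^*(xy)=\ez_\vt(b_1,b_2)\,b_1^*(x)\,b_2^*(y).
\end{equation}
Hence $\vt$ attains its maximum on $\Pol(b)$ only at $|b_1|$. Moreover, \eqref{vertex} shows that the sign depends only on $b$ and this vertex. So every vertex carries a sign, and we must show that each sign is $1$. This is clear at $0$ and $\nu$.

Let $e$ be an edge with neither end in $\{0,\nu\}$. Let $\xi$ be a linear form attaining its maximum exactly on $e$. Proposition \ref{upto}, for the preorder of $\xi$, gives
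$$b\equiv\ez\,x_+x_0x_-,$$
where $\ez$ is a sign and each factor is $1$ or a root vector of the indicated class. Choose a small $\kappa>0$ such that $\xi\pm\kappa\hgt$ are generic. The form $\xi-\kappa\hgt$ separates $(x_+,x_0x_-)$, and $\xi+\kappa\hgt$ separates $(x_+x_0,x_-)$. All members of these pairs are normalized up to sign. By \eqref{pair}, the two forms therefore have their unique maxima at $|x_+|$ and $|x_+x_0|$. These are the unique points of $e$ of least and greatest height, so they are its two ends.

Since the ends are not $0$ or $\nu$, both $x_0x_-$ and $x_+x_0$ have weight $<\nu$. By induction they are normalized. Then \eqref{pair} shows that both ends of $e$ carry the sign $\ez$.

The form $b^*$ is nonzero on some word $\theta_{j_1}\cdots\theta_{j_m}$. All partial sums $j_1+\cdots+j_t$ lie in $\Pol(b)$, so $\dim\Pol(b)\geq3$. By Balinski's theorem, all vertices other than $0$ and $\nu$ carry the same sign. Choose $i$ with $t_i(b)>0$. By Lemma \ref{easy}(a), $t_i(b)\,i$ is such a vertex, and its sign is $1$.
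\end{proof}

\subsection{A transfer lemma}
In rank two the argument fails, because removing $0$ and $\nu$ disconnects the polygon. We therefore map $\bff_\cZ$ to algebras where the signs are known.

Let $\Bbbk$ be $\bbZ$, or $\bbF_p$ with $p$ odd. Let $T$ be a $\Bbbk[v,v^{-1}]$-algebra with a given basis, and let $\cL_T$ be the $\Bbbk[v^{-1}]$-span of this basis. An element of $T$ is normalized if it is congruent to a basis element modulo $v^{-1}\cL_T$.

\begin{lemma}\label{transfer}
Let $\phi:\bff_\cZ\to T$ be a homomorphism of $\cZ$-algebras such that
\begin{enumerate}
\item[(a)] every $\phi(\theta_i^{(n)})$ is normalized;
\item[(b)] if $(x,y)$ is separated and $\phi(x),\phi(y)$ are normalized, then so is $\phi(xy)$.
\end{enumerate}
Then {\rm(P)} holds for $\bff$.
\end{lemma}
\begin{proof}
We show by induction on the weight that $\phi$ preserves normalized elements. It suffices to treat $b\in\bfB\setminus\{1\}$. Choose $i$ with $t_i(b)>0$. By Lemma \ref{easy}(a) and \eqref{BE}, $b$ is a PBW element $\theta_i^{(n)}\La(b')$ for $\vt^i$ with $n>0$, plus a $v^{-1}\bbZ[v^{-1}]$-combination of other such elements. Their images are normalized by (a), (b) and induction. So $\phi(b)$ is normalized.

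Now let $(x,y)$ be a separated pair of normalized elements. Then $\phi(xy)$ is normalized by (b). Since $1\neq-1$ in $\Bbbk$, the element $-xy$ cannot be normalized. By \eqref{pair}, $xy$ is.
\end{proof}

\subsection{Folding modulo an odd prime}
The homomorphism in the next proof is the one studied by Shoji-Zhou and Ma-Shoji-Zhou (see \cite{MSZ}). We include its construction.

\begin{lemma}\label{odd}
Let $p$ be an odd prime. Property {\rm(P)} holds for the datum with $I=\{i,j\}$, $(i,i)=2$, $(j,j)=2p$ and $(i,j)=-p$.
\end{lemma}
\begin{proof}
Let $\tilde\bff$ be the algebra of the simply-laced star with centre $i$ and leaves $j_1,\dots,j_p$. Let $a$ be the automorphism that permutes the leaves cyclically. The rule $j\mapsto\sum j_s$ identifies $\bbZ I$ isometrically with the invariant weights. Call the elements in the image of $1+a+\cdots+a^{p-1}$ on the integral form norms, and put
$$T=\tilde\bff_\cZ^{\,a}/\{\text{norms}\}.$$
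This is an algebra over $\bbF_p[v,v^{-1}]$, with basis the $a$-fixed elements of $\tilde\bfB$. The same construction applied to $\tilde\bff_\cZ\otimes\tilde\bff_\cZ$ gives $T\otimes T$. So $T$ inherits the coproduct. It also inherits the bilinear form, with values in $\bbF_p((v^{-1}))$, and this form is nondegenerate by (B1).

Let $\tau_i^{(n)}$ and $\tau_j^{(n)}$ be the classes of the basis elements $\theta_i^{(n)}$ and $\prod_s\theta_{j_s}^{(n)}$. We claim that they generate $T$. Let $b\neq1$ be a fixed basis element, and let $O$ be an orbit of vertices $u$ with $t_u(b)>0$. Choose an invariant generic form $\vt$ that is positive on $O$ and negative on the weights $\leq|b|$ outside $\bbN O$. Then $b\in F_{>0}$, so $b=B_\vt(b_1,b_2)$ with $b_1\neq1$. Both $b_1$ and $b_2$ are fixed by $a$, so $b_1$ gives one of the $\tau^{(n)}$. Since $b_1b_2\in b+F_{>\vt(|b_1|)}$, the claim follows by induction on the weight and descending induction on $\vt(|b_1|)$.

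In $T$ we have
$$r(\tau_j)=\tau_j\otimes1+1\otimes\tau_j,\qquad(\tau_j,\tau_j)=(1-v^{-2p})^{-1},\qquad\tau_j^n=[n]^!_{v^p}\,\tau_j^{(n)},$$
and the corresponding formulas for $\tau_i$. Hence the inner products of monomials in the $\tau^{(n)}$ are those of the monomials of $\bff$, reduced modulo $p$. These monomials span $T$, and the form on $T$ is nondegenerate. So there is a homomorphism $\phi:\bff_\cZ\to T$ with $\phi(\theta^{(n)})=\tau^{(n)}$. It commutes with $r$ and satisfies Lemma \ref{transfer}(a).

To check (b), let a generic $\vt$ separate $(x,y)$, and suppose that $\phi(x)$ and $\phi(y)$ are normalized. Extend $\vt$ to an invariant form for the star. It is still generic, and we use its preorder. Lift $\phi(x)$ to an invariant normalized element $\tilde x$.

By \eqref{defLa}, $\tilde x-\La(\tilde x)=\mu(\La\otimes\La)(w)$, where $w$ is an invariant sum of components $r_{(\nu',\nu'')}(\tilde x)$ with $\vt(\nu'')<0$. Since $x\in\bff^+_\vt$, the image of $w$ in $T\otimes T$ is zero. So $w$ is a norm. The map $\mu(\La\otimes\La)$ is integral and commutes with $a$, so $\La(\tilde x)$ is also a lift of $\phi(x)$. In particular $\La(\tilde x)\not\equiv0$, and it is normalized by Proposition \ref{upto}(a). It lies in $\tilde\bff^+_\vt$.

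In the same way, $\phi(y)$ has an invariant normalized lift in $\tilde\bff^-_\vt$. The product of the two lifts is invariant, and is normalized by Lemma \ref{easy}(b). So it is congruent to a fixed basis element, and $\phi(xy)$ is normalized.
\end{proof}

\subsection{The general case}
\begin{theorem}\label{P}
Property {\rm(P)} holds for every symmetrizable Cartan datum.
\end{theorem}
\begin{proof}
By Proposition \ref{rank2} and Lemma \ref{easy}(b), we may assume that $I=\{i,j\}$ and $(i,j)=-m<0$. Write $(i,i)=2d$ and $(j,j)=2d'$. Both $d$ and $d'$ divide $m$. Choose chains of divisors
$$d=e_0\mid e_1\mid\cdots\mid e_s=m,\qquad d'=e'_0\mid e'_1\mid\cdots\mid e'_{s'}=m$$
with prime successive quotients. Define a new datum on the path $i_0,\dots,i_s,j_{s'},\dots,j_0$ by
\begin{gather*}
(i_t,i_t)=2e_t,\qquad(i_{t-1},i_t)=-e_t,\qquad(i_s,j_{s'})=-m,\\
(j_t,j_t)=2e'_t,\qquad(j_{t-1},j_t)=-e'_t,
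\end{gather*}
all other pairs being orthogonal. Up to scaling, each of its rank two subdata is covered by Lemma \ref{easy} or Lemma \ref{odd}. By Proposition \ref{rank2}, its algebra $\hat\bff$ satisfies (P).

We embed $\bff$ in $\hat\bff$ by contracting the two halves of the path; compare the edge contractions of \cite{Li}. The vectors $\beta_i=\sum i_t$ and $\beta_j=\sum j_t$ arise from $i_0$ and $j_0$ by successive simple reflections, so they are real roots. The map $i\mapsto\beta_i$, $j\mapsto\beta_j$ is an isometric embedding of $\bbZ I$.

Choose convex orders for the two halves, and let $X_i$ and $X_j$ be the root vectors of weights $\beta_i$ and $\beta_j$. The halves are disjoint. So Section \ref{ray} gives one linear form $\xi$ that vanishes on $\beta_i$ and $\beta_j$ and is negative on the other nonzero left weights of $X_i$ and $X_j$.

Define $\phi(\theta_i)=X_i$ and $\phi(\theta_j)=X_j$ on the free algebra. Then
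\begin{equation}\label{face}
r(\phi(x))=(\phi\otimes\phi)\,r(x)+\text{terms whose left weight has }\xi<0.
\end{equation}
It follows that $\phi$ multiplies the bilinear form by a scalar in each weight. The form on $\hat\bff$ is anisotropic, so $\phi$ descends to $\bff$. By Theorem \ref{T2}(a), $\phi(\theta_i^{(n)})$ and $\phi(\theta_j^{(n)})$ are root vectors for $n>0$. Hence $\phi(\bff_\cZ)\subset\hat\bff_\cZ$, and Lemma \ref{transfer}(a) holds.

Suppose that $\vt$ separates $(x,y)$, and extend it to a form $\hat\vt$ on the larger lattice. By \eqref{face}, $\xi+\kappa\hat\vt$ separates $(\phi(x),\phi(y))$ for small $\kappa>0$. So (P) for $\hat\bff$ gives Lemma \ref{transfer}(b), and the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Part (a) follows from Proposition \ref{upto}(b) and \eqref{mE}. By Theorem \ref{P} and Section \ref{sep}, all signs $\ez(\bfc)$ are $1$. So (b) follows from \eqref{CB}, Proposition \ref{upto}(c) and Corollary \ref{label}. Part (c) follows from \eqref{expand}, \eqref{BE} and (B4). \qed

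\section{The construction in Ringel-Hall algebras}

\subsection{Acyclic quivers}
Let $Q$ be a connected acyclic quiver that is not Dynkin. Let $\cH^*_q$ be its twisted Ringel-Hall algebra over $\bbF_q$, with basis $u_{[M]}$ and $v=\sqrt q$. Write $g^L_{MN}$ for the Hall numbers and $a_M=|\mathrm{Aut}\,M|$. With $\langle-,-\rangle$ now denoting the Euler form,
\begin{align*}
u_{[M]}*u_{[N]}&=v^{\langle\udim M,\udim N\rangle}\sum_{[L]}g^L_{MN}u_{[L]},\\
r(u_{[L]})&=\sum_{[M],[N]}v^{\langle\udim M,\udim N\rangle}g^L_{MN}\frac{a_Ma_N}{a_L}\,u_{[M]}\otimes u_{[N]}.
\end{align*}
The specialization $\bff_\cZ\to\cH^*_q$ respects both operations (\cite{Gr}).

Let $\beta_0,\beta_{-1},\dots$ and $\beta_1,\beta_2,\dots$ be the dimension vectors of the indecomposable preprojective and preinjective modules. We number them by a sequence adapted to $Q$, as in \cite[Section 5.2]{XXZ}. Let $\rho_{\rm reg}$ consist of the other positive roots, which are the dimension vectors of the indecomposable regular modules. Consider the preorder
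$$\{\beta_0\}<\{\beta_{-1}\}<\cdots<\rho_{\rm reg}<\cdots<\{\beta_2\}<\{\beta_1\}.$$
Its finite initial and final segments are inversion sets of Weyl group elements $w$. The forms $\pm\hgt\circ w$ therefore show that it is convex. Call a module pure if the dimension vectors of its indecomposable summands lie in one class.

\begin{proposition}\label{hall}
For this preorder, $\La$ specializes to the map $\La'$ that fixes $u_{[M]}$ when $M$ is pure and kills it otherwise.
\end{proposition}
\begin{proof}
Let $M_1,\dots,M_k$ be nonzero pure modules with increasing classes. For $s<t$ we have $\Hom(M_t,M_s)=0$ and $\Ext^1(M_s,M_t)=0$. Put $M=\bigoplus M_t$ and $d=\sum_{s<t}\dim\Hom(M_s,M_t)$. Then
$$u_{[M_1]}*\cdots*u_{[M_k]}=v^du_{[M]},\qquad a_M=v^{2d}\prod a_{M_t}.$$
So $u_{[M_1]}\otimes\cdots\otimes u_{[M_k]}$ occurs in the iterated coproduct of $u_{[L]}$ only for $L\cong M$, and then with coefficient $v^{-d}$. Every module has exactly one such decomposition, up to isomorphism. Hence $\La'$ satisfies the recursion \eqref{defLa}.
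\end{proof}

Thus, whether $Q$ is tame or wild, the root vectors of the class $\rho_{\rm reg}$ are the nonzero restrictions of canonical basis elements to regular modules.

\subsection{Tame quivers}
Let $Q$ be tame. Xiao-Xu-Zhao use the elements
$$N(\bfd,t_\lambda)=\langle M(\bfd_-)\rangle*\langle M(\bfd_0)\rangle*S_\lambda*\langle M(\bfd_+)\rangle,$$
whose factors are preprojective, non-homogeneous regular, homogeneous regular and preinjective. They prove that these elements are orthonormal modulo $v^{-1}$. They also prove that, for aperiodic $\bfd$, the difference $B(\bfd,t_\lambda)-N(\bfd,t_\lambda)$ is a $v^{-1}\bbZ[v^{-1}]$-combination of such elements (\cite[Sections 8.5 and 11]{XXZ}).

By Proposition \ref{hall}, $\La'$ fixes or kills each $N(\bfd,t_\lambda)$. Together with Proposition \ref{upto}(a), this shows that $B(\bfd,t_\lambda)\neq1$ is semistable exactly when its index involves a single class. So our PBW basis consists of the elements
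$$\langle M(\bfd_-)\rangle*\La\big(B((0,\bfd_0,0),t_\lambda)\big)*\langle M(\bfd_+)\rangle,\qquad\bfd\text{ aperiodic}.$$
Such an element agrees with $N(\bfd,t_\lambda)$ modulo $v^{-1}$, so the bar-invariant element attached to it is $B(\bfd,t_\lambda)$. This identifies $\cG$ with the aperiodic index set of \cite{XXZ}. Under this identification, Theorem \ref{T1}(b) takes the form of their equality $C(\bfd,t_\lambda)=B(\bfd,t_\lambda)$.

\end{document}
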